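# Three-term contiguous relations and the singularities $D_4$, $E_6$, $E_7$, $E_8$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the rank two systems of rational difference equations, in any number of variables, whose turning points form a normal hypersurface of degree at least two. No series or integral representation of the solutions is assumed. We show that the degree must be $2$, $4$, $6$ or $10$. Up to gamma factors and an affine substitution, the system is then the system of contiguous relations for, respectively, the Gauss function, the ${}_3F_2(1)$ series, the Saalschützian ${}_4F_3(1)$ series, or the very-well-poised ${}_9F_8(1)$ series.

The proof reconstructs, from the asymptotics of the system, a deformation of a surface singularity of type $D_4$, $E_6$, $E_7$ or $E_8$. The Coxeter groups $S_6$, $W(D_6)$ and $W(E_7)$ that act on the last three families arise as stabilizers of a root.

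## 1. Introduction

Gauss showed that any three of the series $F(a+i,b+j;c+l;\zeta)$, with $i,j,l\in\mathbb Z$, are linearly dependent over the rational functions. For series with more parameters, such contiguous relations generally need more terms. Three classical families of unit argument still need only three: the ${}_3F_2(1)$ series, the Saalschützian ${}_4F_3(1)$ series, and Bailey's very-well-poised ${}_9F_8(1)$ series. In the last two cases, nonterminating series must be taken in suitable pairs.

The same three families have hidden symmetries. Beyer, Louck and Stein [BLS] described the ${}_3F_2(1)$ relations of Thomae and Whipple in terms of $S_6$. Formichella, Green and Stade [FGS] found that $W(D_6)$ governs the relations for a sum $K$ of two Saalschützian ${}_4F_3(1)$ series. For ${}_9F_8(1)$ the group is $W(E_7)$; see [BRS] and [GMS]. In each case the identities were derived first and the group was recognized afterwards. It is natural to ask whether the list continues, perhaps with multiple series or integrals, and why these groups occur.

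The corresponding question for two-term contiguous relations is answered by the theorem of Ore and Sato [Or], [Sat]: every rank one system is solved by a product of gamma functions, exponentials and a rational function. Systems of higher rank were studied by Aomoto [Ao], Loeser and Sabbah [LS], [Sab], and Gosper [Go], and recently under the name of conservative matrix fields [WLKSK]. Leonard's theorem [Le] characterizes certain terminating series, but it presupposes dual families of orthogonal polynomials. We know of no published classification of rank two systems as such.

In this paper we prove that, under a nondegeneracy condition on the turning points, **the four classical families are the only rank two systems**, up to affine substitutions (Theorem 7.6). All four satisfy the condition. It does exclude systems in one or two variables, confluent limits, and restrictions of the classical systems to special subspaces, and we make no claim about these.

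The proof starts from the exponent $S$ in the asymptotic expansion of a solution. We show that $S$ is singular along exactly $6d-2$ hyperplanes, where $2d$ is the degree of the turning hypersurface (Sections 3 and 4). By Padé approximation we construct a family of surfaces whose periods are the equations of these hyperplanes (Section 5). Counting roots determines $d$ and $S$ (Section 6). Finally, $S$ determines the system up to translation (Section 7).

The same root systems occur in the geometry of the discrete Painlevé equations and their hypergeometric solutions [Sak], [KMNOY]. Rudenko [Ru] explained the $W(D_6)$ symmetry of tetrahedra by periods of rational elliptic surfaces, and Venkatesh and Wang [VW] interpreted that of $6j$ symbols by Langlands duality. These works begin with a particular geometric object, whereas here the surface is recovered from an arbitrary nondegenerate system.

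## 2. Difference systems: basic definitions and examples

Let $V=\mathbb C^n$ and $\Lambda=\mathbb Z^n$.

**Definition 2.1.** A *system* is a family $A_v\in PGL_2(\mathbb C(x))$, $v\in\Lambda$, with
$$A_{u+v}(x)=A_u(x+v)A_v(x).$$
It is *equivalent* to each of its gauge transforms $G(x+v)A_v(x)G(x)^{-1}$, where $G\in PGL_2(\mathbb C(x))$.

If the translates of a function span a two-dimensional space over $\mathbb C(x)$, then a basis $\psi$ satisfies $\psi(x+v)=A_v(x)\psi(x)$, and so defines a system. By the Ore–Sato theorem, working in $PGL_2$ amounts to ignoring gamma and exponential factors.

Let $\tilde A_v$ be a representative of $A_v$ with coprime polynomial entries, and let $A_v^0$ be its homogeneous part of top degree. Write $\operatorname{disc}=\operatorname{tr}^2-4\det$.

**Definition 2.2.** A system is *of Poincaré type* if $\det A^0_v\ne0$ for all $v$. Its *discriminant* $\Delta$ is the greatest common divisor of the polynomials $\operatorname{disc}A^0_v$, taken over all $v$ and all equivalent systems of Poincaré type. The system, or any equivalent one, is *nondegenerate* if $\deg\Delta\ge2$ and the *turning hypersurface* $B=\{\Delta=0\}$ is normal. The last condition means that $\{\Delta=d\Delta=0\}$ has codimension at least three in $V$.

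Thus $B$ is the locus where the two characteristic roots coincide in every direction. A normal $B$ is irreducible.

**Remark 2.3.** Suppose some $\operatorname{disc}A^0_v$ is not a square. Then the $A_u^0$ are unique up to scalars and simultaneous conjugation. Indeed, the homothety classes of lattices at the hyperplane at infinity form a tree, and a gauge of Poincaré type gives a vertex fixed by all shifts. A second fixed vertex would force a fixed neighbor, that is, a rational eigenline of $A_v^0$.

We now define the four classical systems. Put
$$a(k)=\zeta\prod_{i=1}^p(k+a_i),\qquad b(k)=\prod_{i=1}^p(k+b_i),\qquad T(k)=\zeta^k\prod_{i=1}^p\frac{\Gamma(k+a_i)}{\Gamma(k+b_i+1)}.$$
The parameter space $V^*$ is given by the following table, and $\Lambda^*$ is its set of integer points.

| $d$ | $p$ | conditions | $\dim V^*$ | series |
|---|---|---|---|---|
| 1 | 2 | $\zeta\ne0,1$ fixed, $b_2=0$ | 3 | ${}_2F_1(\zeta)$ |
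| 2 | 3 | $\zeta=1$, $b_3=0$ | 5 | ${}_3F_2(1)$ |
| 3 | 4 | $\zeta=1$, $b_4=0$, $\sum a_i=\sum b_i$ | 6 | Saalschützian ${}_4F_3(1)$ |
| 5 | 8 | $\zeta=1$, $b_i=-a_i$, $\sum a_i=0$ | 7 | very-well-poised ${}_9F_8(1)$ |

Let $\mathcal T$ consist of the rational functions of $k$, over $\mathbb C(V^*)$, whose poles are simple and lie among $j-a_i$ and $-j-b_i$, with $j\ge1$. Define $\mathcal S$ in the same way, using $j-a_i$ and $1-j-b_i$. For $d=3$, require degree at most $2$ in $\mathcal T$ and at most $0$ in $\mathcal S$. For $d=5$, require elements of $\mathcal T$ to be odd of degree at most $5$, and elements of $\mathcal S$ to be invariant under $k\mapsto1-k$ and of degree at most $0$. Put
$$\delta R=R(k+1)a(k)-R(k)b(k).$$
Then $T\,\delta R$ is the forward difference of $RbT$. Integer shifts of the parameters preserve $\mathcal T\,T$ and $\mathcal S\,bT$, so they act on $\mathcal T/\delta\mathcal S$.

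Set $\kappa=k$ and $M=a-b$ if $d\le3$, and set $\kappa=k^2$ and $M=(a-b)/2k$ if $d=5$. In all cases $M=M_2\kappa^2+M_1\kappa+M_0$. Modulo $\delta\mathcal S$ one can remove outermost poles, and for $d\le2$ leading terms, one at a time. This identifies $\mathcal T/\delta\mathcal S$ with the polynomials of degree at most two in $\kappa$ modulo $M$, after division by $k$ when $d=5$. We obtain a rank two system $A^*$.

This is the system of contiguous relations for sums of the terms $RT$ whose boundary contributions vanish or cancel. For example, the contributions from $k=+\infty$ and $k=-\infty$ cancel in the function $K$ of [FGS].

**Proposition 2.4.** *The system $A^*$ is nondegenerate, with discriminant $\Delta^*=M_1^2-4M_0M_2$ of degree $2d$.*

*Proof.* We first check normality. Let $g_a=\gcd(a,a')$ and $g_b=\gcd(b,b')$. The derivatives of $a(k)$ with respect to the $a_i$ span the multiples of $g_a$ of degree less than $p$, and similarly for $b$.

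For $d\le3$ we may drop the condition $b_p=0$, by translation invariance. The derivatives of $a-b$ then span all polynomials of degree less than $p$, unless $\deg g_a+\deg g_b\ge3$ or $g_a,g_b$ share a root. For $d=5$ they span all odd polynomials of degree at most $7$, unless $\deg g_a\ge3$ or $g_a$ is an even quadratic. These exceptions have codimension three, also within the balancing hyperplane. Outside them the nonconstant $M_i$ have independent differentials, so $\Delta^*$ is singular only where $M=0$. That locus is empty or of codimension three.

Call the points $\kappa=-a_i$ and $-b_j$ ($j<p$) *marked*, together with $\infty$ if $d\le2$. For $d=5$ mark the points $a_i^2$ instead. The group $\Lambda^*$ is generated by shifts that multiply $T$ by a function with leading part
$$\mu_v=\frac{\kappa-\kappa_1}{\kappa-\kappa_2},\qquad \kappa_1,\kappa_2\text{ marked}.$$
Here differences involving $\infty$ are read as $1$, and $M(\infty)$ as $M_2$. One reduction step removes the new pole. After clearing its denominator, the shift acts on quadratic polynomials by a polynomial matrix whose leading part is multiplication by $M(\kappa_2)\mu_v$ modulo $M$. On the quotient by $M$, this operator has
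$$\det=M(\kappa_1)M(\kappa_2),\qquad \operatorname{disc}=(\kappa_1-\kappa_2)^2\Delta^*. \tag{2.1}$$

Near a point where $M_i\neq0$, take as a basis the two monomials other than $\kappa^i$, made homogeneous by powers of a linear form not vanishing there. This gauge is of Poincaré type, and the matrices just described are regular at the point. The differences $\kappa_1-\kappa_2$ have no common zero outside finitely many lines, so the discriminant divides $\Delta^*$. By Remark 2.3, every $\operatorname{disc}A_v^0$ is $\Delta^*$ times a square, and equality follows. ∎

The linear factors of the determinants in (2.1) are
$$a_i-b_j\quad(d\le3),\qquad \sum a_i-\sum b_i\quad(d=2),\qquad a_i+a_j,\ i<j\quad(d=5). \tag{2.2}$$
We denote these forms by $\ell^*$. There are $4$, $10$, $16$ or $28$ of them.

We will prove the following about an arbitrary nondegenerate system $A$.

(i) Its discriminant has degree $2d$, with $d\in\{1,2,3,5\}$.

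(ii) For $d=2,3,5$, it determines a deformation of the singularity $E_6$, $E_7$ or $E_8$, respectively, with one persistent node and with linear periods.

(iii) It is equivalent to $A^*_{\iota v}(\iota x+c)$ for a linear map $\iota:V\to V^*$ and some $c\in V^*$. When $d=5$, this holds for $v$ in a subgroup of $\Lambda$ of index at most two.

## 3. Formal solutions at infinity

Replace $x$ by $x/\hbar$, so that shifts become $x\mapsto x+\hbar v$. We expand in powers of $\hbar$, and global series are always homogeneous in $(x,\hbar)$. A *divisor* $D$ will mean an irreducible conic hypersurface in $V$. A series is *regular at $D$* if none of its coefficients has a pole along $D$. It is a *unit at $D$* if its inverse is regular too.

The first lemma is a variant of Sabbah's result that the poles of a holonomic difference system lie on rational hyperplanes [Sab].

**Lemma 3.1.** *Let $A$ be of Poincaré type. There are a graded reflexive rank two $\mathbb C[x,\hbar]$-module $E\subset\mathbb C(x,\hbar)^2$, standard at the prime $\hbar$, and a finite set $\mathcal H$ of rational hyperplanes, with the following property. The shift by $v$ preserves the homothety classes of $E$ at all height one primes, except possibly at primes $\ell-c\hbar$ with $\{\ell=0\}\in\mathcal H$ and $\ell(v)\ne0$.*

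*Proof.* Set $\hbar=1$. For an irreducible hypersurface $Y\subset V$ with local ring $O_Y$, let $\nu_Y(v)$ be the homothety class of $A_v^{-1}O_Y^2$. For a basis vector $u$ we have $\nu_Y(v+u)=\nu_Y(v)$, unless $\det\tilde A_u$ vanishes on $Y+v$. This happens only for finitely many orbits of $Y$, and only for $v$ in finitely many cosets of the stabilizer $\Lambda_Y$.

The group $\Lambda/\Lambda_Y$ is free of positive rank. If the rank is at least two, the complement of a large box in it is connected. So $\nu_Y$ is constant outside finitely many cosets, and we assign that constant value to $Y$. If the rank is one, then $Y=\{\ell=c\}$ with $\ell$ a primitive integral form, and $\nu_Y$ is constant for $\ell(v)\gg0$ and for $\ell(v)\ll0$. Assign the first value if $\operatorname{Re}c\ge0$, and the second otherwise.

These assignments commute with shifts, apart from the stated exceptions. They are standard for all but finitely many $Y$, so they define $E$. ∎

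The module $E$ is free at each height two prime $(D,\hbar)$. We call the gauge given by a homogeneous basis there *adapted to $D$*. If $D\notin\mathcal H$, every $A_v$ is regular and invertible at $D$ in this gauge.

Suppose now that $\Delta$ is homogeneous of degree $2d\geq 2$, with $B$ normal. Suppose also that some $A_v^0$ has nonzero trace, and discriminant equal to $\Delta$ times a nonzero square. Let $X$ be the double cover $w^2=\Delta$. A bar denotes the involution $w\mapsto-w$, and the words *odd* and *even* refer to it.

The $A_u^0$ commute in $PGL_2$, so they lie in the torus centralizing $A_v^0$. In an eigenbasis of $A_v^0$, with eigenvalues $\alpha\ne\beta$, a line spanned by $(1,s)$ with $s=O(\hbar)$ is invariant when
$$s(x+\hbar v)(A_{11}+A_{12}s)=A_{21}+A_{22}s. \tag{3.1}$$
This determines the coefficients of $s$ successively, dividing only by $\alpha-\beta$. Hence each eigenline lifts uniquely to a formal invariant line. By uniqueness, both lifts are invariant under all of $\Lambda$.

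Choose generators $e_+$ and $e_-=\bar e_+$ of these lines, and put
$$e=(e_+,e_-),\qquad\sigma=e\operatorname{diag}(1,-1)e^{-1}.$$
In the basis $e$, the system becomes $\operatorname{diag}(\lambda_v,1)$, where $\lambda_v\bar\lambda_v=1$. Let $z_v=\lambda_v|_{\hbar=0}$. This is the ratio of the eigenvalues of $A_v^0$.

**Definition 3.2.** Such a system is *admissible* if

(a) for some $v$, the function $\operatorname{disc}A_v^0/\det A_v^0=z_v-2+z_v^{-1}$ has a simple zero along $B$;

(b) for every divisor $D\ne B$, the series $\sigma$ is regular at $D$ in some gauge.

Admissibility is preserved by restriction to a subgroup of finite index in $\Lambda$.

**Lemma 3.3.** *A nondegenerate system is admissible.*

*Proof.* Choose a gauge and a $v$ for which $\operatorname{disc}A_v^0$ has a simple zero along $B$. Then $\operatorname{disc}/\det$ has order at most one there. Since $B\notin\mathcal H$, in a gauge adapted to $B$ the determinant is a unit, while the discriminant still has odd order by Remark 2.3. This proves (a).

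In particular the trace is nonzero, so all nonzero $\operatorname{disc}A^0_u$ agree modulo squares. For each $D\ne B$, one of them is a unit at $D$ in some gauge. Therefore they equal $\Delta$ modulo squares, $\deg\Delta$ is even, and (3.1) gives (b). ∎

From now on $A$ is admissible and is written in a gauge adapted to $B$. Note that $z_v=1$ on $B$ for all $v$. If $\Delta=q_H^2$ on a hyperplane $H$, we write $H^\pm$ for the two components $w=\pm q_H$ above $H$.

**Lemma 3.4.** *There is a homogeneous polynomial $J(x,\hbar)$, with $J(x,0)$ not divisible by $\Delta$, such that for each divisor $D\ne B$ the basis $e$ can be chosen as follows.*

*(i) Both $Je$ and $Je^{-1}$ are regular at $D$.*

*(ii) All $\lambda_v$ are units at $D$, unless $D$ is one of finitely many hyperplanes $H=\{\ell=0\}$, with $\ell$ primitive and integral, on which $\Delta$ is a square. In that case, along $H^+$,*
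$$\lambda_v=(\text{unit})\cdot\hbar^{m\ell(v)}\,\frac{g(\ell/\hbar+\ell(v))}{g(\ell/\hbar)},\qquad g(y)=\prod_c\Gamma(y-c)^{m_c},\quad m=\sum_c m_c, \tag{3.2}$$
*with finitely many nonzero integers $m_c$.*

*Proof.* The degree zero series on $X$ that are regular above $D$ form a regular semilocal ring of dimension two. Extend $E$ to this ring, and let $e_\pm$ generate its intersections with the invariant lines.

By (b), each prime factor of $\det e$, computed in a basis of $E$, divides a polynomial in $(x,\hbar)$, and none is $\hbar$. Apart from the exceptional primes of Lemma 3.1, this finite set of factors is stable under shifts. No hypersurface has a finite orbit, so only exceptional primes occur. This proves (i), if $J$ includes these factors and the denominators relating $E$ to the standard module.

Likewise $\lambda_v$ has zeros and poles only at exceptional primes, and only if $\ell(v)\ne0$. If $\Delta$ is not a square on $H$, these primes are fixed by the involution, and $\lambda_v\bar\lambda_v=1$ excludes them. Otherwise take $v$ with $\ell(v)=1$, and write $\lambda_v=(\text{unit})\prod(\ell-c\hbar)^{m_c}$ along $H^+$. The cocycle relation gives (3.2). ∎

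Call $H$ *visible* if $m\ne0$, and then put $\ell_H=m\ell$. Thus
$$\operatorname{div}z_v=\sum_{H\text{ visible}}\ell_H(v)\,(H^+-H^-). \tag{3.3}$$
For $A^*$, the function $z_v$ is the ratio of the values of $\mu_v$ at the two roots of $M$. It follows that the forms $\ell_H$ of $A^*$ are, up to sign, those in (2.2).

The cocycle relation says that the form with components $\partial_i(e^{\hbar\partial_i}-1)^{-1}\log\lambda_i$ is closed, where $i$ runs over a basis of $\Lambda$. So locally
$$\log\lambda_v=\Psi(x+\hbar v)-\Psi(x),\qquad \Psi=\hbar^{-1}S+\Psi_0+\hbar\Psi_1+\cdots.$$
Here $\partial_vS=\log z_v$. By homogeneity we may take $S=\sum x_i\log z_i$. Near $B$ we use the branches of $\log z_v$ that vanish on $B$, so that $S$ is odd. We call $S$ the *action*.

## 4. Turning points

Let $\Omega_v$ be the traceless part of
$$\hbar(\partial_ve)e^{-1}+\tfrac12\hbar(\partial_v\Psi)\,\sigma. \tag{4.1}$$
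It is even and independent of the choice of $e$, and it satisfies $\hbar\partial_v\sigma=[\Omega_v,\sigma]$.

**Lemma 4.1.** *The series $\Omega_v$ is regular along $B$.*

*Proof.* Let $x_0$ be a general point of $B$, and let $\mathfrak o=\mathbb C[[x-x_0,\hbar]]$. Represent $A_v$ in $SL_2(\mathfrak o)$ by a matrix that is unipotent at the closed point. The operators $\tau_v=A_v^{-1}e^{\hbar\partial_v}$ on $\mathfrak o^2$ commute, and $\tau_v-1$ is topologically nilpotent. Hence $\log\tau_v=\hbar\partial_v-\Omega$, for a traceless matrix $\Omega$ over $\mathfrak o$.

Write this connection in the basis $e$. It commutes with every $\tau_u$, and some $z_u$ is not $1$, so its off-diagonal entries vanish order by order. The difference $\beta$ of its diagonal coefficients satisfies
$$\beta(x+\hbar u)-\beta(x)=\hbar\partial_v\log\lambda_u\qquad(u\in\Lambda).$$
So $\beta-\hbar\partial_v\Psi$ is independent of $x$. It is also odd, and hence zero. Thus $\Omega=\Omega_v$. ∎

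Near a smooth point of $B$ on no visible hyperplane, $S$ and all $\partial_vS$ are odd holomorphic functions on $X$. Hence $S$ is divisible by $w^3$. Put
$$f=(S/w^3)|_B.$$
This is a rational function on $B$, homogeneous of degree $1-3d$, and nonzero by Definition 3.2(a).

Next let $x_0$ be a smooth point of $B$ on a hyperplane $H$ where $\Delta$ is a square. Then $H$ is the tangent hyperplane at $x_0$, so no other such hyperplane passes through $x_0$. If $q$ is any holomorphic extension of $q_H$, then $q^2-\Delta$ is a local equation of $H$, and $q\mp w$ are local equations of $H^\pm$. When $H$ is visible, (3.3) gives
$$S=L_H\operatorname{artanh}(w/q)+w\cdot(\text{holomorphic}),\qquad L_H=-2\ell_H. \tag{4.2}$$
Since $(q^2-w^2)\operatorname{artanh}(w/q)=qw-2w^3/3q+O(w^5)$, the function $fq$ is holomorphic at $x_0$, and
$$(fq)(x_0)\;d\Delta(x_0)=-\tfrac43\,d\ell_H. \tag{4.3}$$

**Proposition 4.2.** *There are exactly $6d-2$ visible hyperplanes. There are homogeneous polynomials $P$ and $Q$, of degrees $3d-1$ and $4d-2$, such that $f=1/(3P)$ on $B$ and*
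$$\Pi:=P^2-\Delta Q=\mathrm{const}\cdot\prod_{H\text{ visible}}\ell_H\ne0 .$$

*Proof.* The main point is that $f$ has no zeros. Work at a general point of $B$, with $v$ as in Definition 3.2(a). Choose coordinates in which $\partial_v=\partial_t$ and $B=\{t=0\}$. Modulo $\hbar$, the function $-\det\Omega_v=(\partial_tS/2)^2$ has a simple zero. So a gauge transformation over $\mathfrak o$ brings $\Omega_v$ to the form
$$\begin{pmatrix}0&1\\ \mathcal Q&0\end{pmatrix},\qquad \mathcal Q=\varkappa t+O(t^2,\hbar),\qquad \varkappa t^3=\tfrac9{16}f^2\Delta^3(1+O(t)). \tag{4.4}$$
Let $u$ be the upper right entry of $\sigma$. The diagonal entries are then $\mp\hbar u'/2$, the lower left entry is $\mathcal Qu-\hbar^2u''/2$, and
$$\mathcal Qu^2-\tfrac12\hbar^2uu''+\tfrac14\hbar^2u'^2=1.$$

Give $t$ weight $2$ and $\hbar$ weight $3$. Solving recursively, we see that $u$ has weight at least $-1$, and that its part of weight $-1$ solves the same equation with $\mathcal Q=\varkappa t$. Differentiating that equation shows that this part is
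$$(\varkappa t)^{-1/2}\sum_{j\ge0}C_j\Bigl(\frac{\hbar^2}{\varkappa t^3}\Bigr)^j,\qquad C_0=1,\quad C_j=\frac{(6j-1)(6j-3)(6j-5)}{96j}\,C_{j-1}.$$
The other entries of $\sigma$ have weight at least $0$.

Return to the global gauge, and write $J^2w\sigma=\sum\hbar^j\sigma_j$. By Lemma 3.4, the rational matrices $\sigma_j$ have poles only on $B$. By the computation above, $\Delta^{3j}\sigma_{2j}$ is a polynomial matrix, and its restriction to $B$ is
$$C_j\,(16/9)^j\,f^{-2j}\,\sigma_0|_B,\qquad\text{where }\sigma_0|_B\ne0.$$
As $j$ is arbitrary, $1/f$ has no pole along any divisor of $B$. By normality, $1/(3f)$ is the restriction of a polynomial $P$.

Now $f$ is holomorphic off the visible hyperplanes, and (4.3) describes it on them. So $P^2/\prod\ell_H$ has neither zeros nor poles on the smooth part of the normal cone $B$. It is therefore a nonzero constant, and the proposition follows. ∎

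On a visible hyperplane $H$ we have $P^2=q_H^2Q$. Hence
$$\Delta=q_H^2,\qquad P=q_Hr_H,\qquad Q=r_H^2\qquad\text{on }H,$$
for a polynomial $r_H$ of degree $2d-1$. At a smooth point of $B$ on $H$ we have $-Q\,d\Delta=d\Pi\ne0$, so $r_H\ne0$ there.

## 5. The action as a period

In this section and the next, $H$ ranges over the visible hyperplanes. We consider polynomials
$$\begin{aligned}F={}&\Delta u_0^2+2Pu_0u_1+Qu_1^2+u_0^3+c_{21}u_0^2u_1+c_{12}u_0u_1^2+c_{03}u_1^3\\&+c_{13}u_0u_1^3+c_{04}u_1^4+c_{05}u_1^5.\end{aligned} \tag{5.1}$$
Here $c_{il}\in\mathbb C[x]$ is homogeneous of degree $6d-2di-(d+1)l$, and is zero if that degree is negative. In the order displayed, these degrees are
$$d-1,\quad 2d-2,\quad 3d-3,\quad d-3,\quad 2d-4,\quad d-5 .$$
Let $F_m$ be the part of $F$ of degree $m$ in $(u_0,u_1)$.

The surface $y^2=F$ has an ordinary node at the origin when $\Pi\ne0$. At a point of $H$ with $F_3(r_H,-q_H)\ne0$, the node becomes an $A_2$ singularity, so one further cycle vanishes. Let $\varpi_H$ be $1/4\pi i$ times the integral of $du_0\,du_1/y$ over that cycle. It is holomorphic near such points of $H$, and homogeneous of degree one. Our aim is to choose $F$ so that $\varpi_H=L_H$ for all $H$.

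To compute $\varpi_H$, put $\Theta(t)=\Delta+2Pt+Qt^2$. Then
$$F(u,tu)/u^2=\Theta(t)+uF_3(1,t)+u^2F_4(1,t)+u^3F_5(1,t).$$
Let $u=U(t,\xi)$ be the local inverse of $\xi=uF_3+u^2F_4+u^3F_5$, and set
$$h(t)=\int_0^1U_\xi\bigl(t,(s^2-1)\Theta(t)\bigr)\,ds=\frac1{F_3(1,t)}+O(\Theta).$$
Integrating first in $u$ gives
$$\varpi_H=\frac1{2\pi i}\oint\sqrt\Theta\,h\,dt=-\frac{\Pi}{2F_3(r_H,-q_H)}+O(\Pi^2). \tag{5.2}$$
The contour surrounds both roots of $\Theta$, and we fix the sign of $\varpi_H$ by taking $\sqrt\Theta=q_H+r_Ht$ on $H$. The terms $F_4$ and $F_5$ enter $h$ with factors $\Theta$ and $\Theta^2$. They therefore affect $\varpi_H$ only by $O(\Pi^2)$ and $O(\Pi^3)$.

Near a point of $B$ with $P\ne0$, let $t_0$ be the small root of $\Theta$, and define the incomplete period
$$S_F=\int_{t_0}^0\sqrt\Theta\,h\,dt=\frac{w^3}{3P}+O(w^5).$$
Adding $c\,u_0^iu_1^l$ to $F$ changes $h$, to leading order, by a nonzero multiple of $c\,t^l\Theta^{i+l-3}$. By the beta integral, the leading change in $S_F$ is a nonzero multiple of
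$$c\,w^{2j+1}/P^{l+1},\qquad j=i+2l-2. \tag{5.3}$$

Near a smooth point of $B$ on $H$, both roots of $\Theta$ are small. The usual reduction gives
$$\sqrt\Theta\,h\,dt=\varpi_H\sqrt Q\,\frac{dt}{\sqrt\Theta}+d\bigl(\sqrt\Theta\cdot(\text{holomorphic})\bigr).$$
Taking $q=P/\sqrt Q$ in (4.2), we obtain
$$S-S_F=(L_H-\varpi_H)\operatorname{artanh}(w/q)+w\cdot(\text{holomorphic}). \tag{5.4}$$

**Definition 5.1.** We say that $F$ has *accuracy $(j,k)$* if $S-S_F=O(w^{2j+1})$ along $B$, and $\varpi_H\equiv L_H$ modulo $\ell_H^k$ for every $H$.

The next lemma, which expresses the normality of the Padé table of $\operatorname{artanh}$, links these two conditions.

**Lemma 5.2.** *Let $F$ have accuracy $(j,k)$, with $j\ge k\ge1$.*

*(i) On $B$ we have $(S-S_F)/w^{2j+1}=c/P^{j+1-k}$, for a homogeneous polynomial $c$ of degree $d(j+2-3k)-(j-k)$.*

*(ii) Near each smooth point of $B$ on $H$, the restriction of $(\varpi_H-L_H)/\ell_H^k$ to $H$ is divisible by $q_H^{j-k}$.*

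*Proof.* At such a point, $(q,\Delta)$ is a regular sequence. Expand functions in powers of $q$ and $\Delta=w^2$, with coefficients in a fixed linear complement of the ideal $(q,\Delta)$. Apply a linear functional to the coefficients in (5.4), and take the part of degree $m$ in $(q,w)$. With $s=w^2/q^2$, we obtain
$$wq^{m-1}\Bigl(\alpha(s)\sum_{i\ge0}\frac{s^i}{2i+1}+\beta(s)\Bigr),\qquad\deg\alpha\le\lfloor m/2\rfloor,\quad\deg\beta<\lceil m/2\rceil.$$
Here $\alpha$ is divisible by $(1-s)^k$, and the bracket is $O(s^j)$.

For $i\ge\lceil m/2\rceil$, the coefficient of $s^i$ in the bracket is $\int_0^1t^{2i}\alpha(t^{-2})\,dt$. We may assume $\alpha$ real. If $\alpha\ne0$, the vanishing of these moments for $i<j$ forces at least $j-\lceil m/2\rceil$ zeros of $\alpha$ in $s>1$. Counting also the zero at $s=1$ gives $m\ge j+k$. This proves (ii).

It also shows that the coefficient of $w^{2j+1}$ has a pole of order at most $j+1-k$ in $q$. So $P^{j+1-k}$ times this coefficient is holomorphic on the smooth part of $B$. Normality and homogeneity give (i). ∎

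Near a point off $B$, choose a branch of $w$, and write $q_H=\varepsilon_Hw$ for each $H$ through that point. Consider a family of homogeneous polynomials $N_H$ on the hyperplanes $H$, all of the same degree. We say that it has *parity $k$* if, near each point off $B$, the functions $\varepsilon_H^kN_H$ are restrictions of one holomorphic function.

**Lemma 5.3.** *A family of odd parity has the form $N_H=\alpha q_H+\beta r_H$, with homogeneous $\alpha,\beta\in\mathbb C[x]$.*

*Proof.* Each of the families $q_HN_H$ and $r_HN_H$ defines a holomorphic function on $\{\Pi=0\}\setminus\operatorname{Sing}B$. The hypersurface $\Pi=0$ is Cohen–Macaulay, and the omitted set has codimension at least two in it. So these functions are restrictions of polynomials $N_1$ and $N_2$.

We have $PN_1-\Delta N_2=\beta\Pi$ for some $\beta$, that is, $P(N_1-\beta P)=\Delta(N_2-\beta Q)$. Since $P$ and $\Delta$ are coprime, $N_1=\alpha\Delta+\beta P$. Restrict to $H$ and divide by $q_H$. ∎

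**Lemma 5.4.** *Suppose that $\varpi_H\equiv L_H$ modulo $\ell_H^k$ for all $H$, where $k\ge2$. Then*
$$N_H=\frac{\Pi\,(\varpi_H-L_H)}{L_H^{k+1}}\bigg|_H$$
*is a family of polynomials of degree $6d-2-k$ and parity $k$.*

*Proof.* The function $N_H$ is holomorphic at smooth points of $B$. Near a point $x_0\notin B$, use the other chart, $\Phi(t,u)=F(tu,u)/u^2$. As a function of $t$, it has a nondegenerate critical point near $-P/\Delta$. Let $\varphi$ be the critical value. Use in place of $u$ the coordinate
$$\chi=\frac1{4\pi i}\int_0^u\oint\frac{dt}{\sqrt\Phi}\,du,\qquad\sqrt\Phi\approx w\,(t+P/\Delta).$$
Then $\varphi(\chi,x)$ is holomorphic near $(0,x_0)$, and $\varphi(0,x)=-\Pi/\Delta$. Computing the period by integrating first in $t$ shows that
$$\varphi(\varepsilon_H\varpi_H,x)=0$$
near general points of each $H$ through $x_0$.

Let $Z(\chi)=\prod_{H\ni x_0}(\chi-\varepsilon_HL_H)$. We claim that, for $1\le i\le k$,
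$$\varphi=YZ+\chi^i\psi,$$
with $Y$ a unit and $\psi$ holomorphic. This is clear for $i=1$. Given such an expression, substitute $\chi=\varepsilon_H\varpi_H$. If $i<k$, we find that $\psi(0,x)$ vanishes on each $H$ through $x_0$. It is then divisible by $Z(0)$, and we can raise $i$ by altering $Y$.

For $i=k$, the same substitution gives $N_H=-\varepsilon_H^k\Delta\,\psi(0,x)$ on $H$. So the family has parity $k$. Each $N_H$ is homogeneous and holomorphic outside codimension two in $H$, and hence is a polynomial. ∎

**Proposition 5.5.** *There is a polynomial (5.1) such that $\varpi_H=L_H$ for every $H$.*

*Proof.* With all $c_{il}=0$, the accuracy is $(2,1)$. By Lemma 5.2(i) and (5.3), suitable choices of $c_{21}$, $c_{12}$ and $c_{03}$ raise it successively to $(3,1)$, $(4,1)$ and $(5,1)$.

Now consider the family
$$N_H=\Pi/(2L_H)+F_3(r_H,-q_H).$$
It has odd parity, since $\sum_{H'\ni x_0}\varepsilon_{H'}\Pi/L_{H'}$ restricts to $\varepsilon_H\Pi/L_H$ on $H$. By (5.2) and Lemma 5.2(ii), $N_H$ is divisible by $q_H^4$. The quotient has odd parity and degree $2d-3<\deg r_H$. So Lemma 5.3 gives $N_H=\alpha q_H^5$ for a single polynomial $\alpha$. Replacing $c_{03}$ by $c_{03}+\alpha\Delta$ makes every $N_H$ zero, and changes $S_F$ only by $O(w^{11})$. The accuracy is now $(5,2)$.

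Next, $c_{13}$ and $c_{04}$ raise the accuracy to $(6,2)$ and $(7,2)$. The family of Lemma 5.4 is then divisible by $q_H^5$. The quotient has odd parity and degree $d-4$, so it vanishes by Lemma 5.3. This gives accuracy $(7,3)$.

At $(7,3)$ the degree in Lemma 5.2(i) is $-4$, so the accuracy is in fact $(8,3)$. There the degree is $d-5$, and a choice of $c_{05}$ gives $(9,3)$.

We make no further changes. Suppose the accuracy is $(k+6,k)$, with $k\ge3$. The polynomials of Lemma 5.4 have degree less than $6d$ and are divisible by $q_H^6$, so they vanish. The accuracy is thus $(k+6,k+1)$. The degree in Lemma 5.2(i) is now $d(5-2k)-5<0$, so the accuracy is $(k+7,k+1)$. By induction, $\varpi_H-L_H$ vanishes to infinite order along $H$. ∎

## 6. Coxeter groups and linear periods

We use the period theorem for simple singularities; see [Lo] and [AGV]. Let $F_0$ be one of
$$u_0^3+u_1^3,\qquad u_0^3+u_1^4,\qquad u_0^3+u_0u_1^3,\qquad u_0^3+u_1^5.$$
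The corresponding root systems are $D_4$, $E_6$, $E_7$ and $E_8$, with Coxeter numbers $\mathsf h=6,12,18,30$. Let $\mathfrak h$ be the Cartan space and $W$ the Weyl group. Consider polynomials $F$ equal to $F_0$ plus terms of lower weight.

The theorem states that the periods of $du_0\,du_1/(4\pi i\,y)$ on $y^2=F$ define a point $\xi\in\mathfrak h/W$ depending polynomially on $F$. The periods of vanishing cycles are the values of the roots at $\xi$. The singular points of the surface correspond, with their types, to the irreducible components of the set of roots vanishing at $\xi$. Finally, the period map identifies the base of the miniversal deformation with $\mathfrak h/W$. For the types $E_r$, this last statement means that $\xi$ determines $F$ up to substitutions
$$u_0\mapsto u_0+\alpha u_1+\beta,\qquad u_1\mapsto u_1+\gamma. \tag{6.1}$$

Fix a root $\theta$, and let $\mathcal R$ be the set of roots $\alpha$ with $(\alpha,\theta)=1$. It has $2\mathsf h-4$ elements and is stable under $\alpha\mapsto\theta-\alpha$. Its restrictions to $\theta^\perp\subset\mathfrak h$ span the dual of $\theta^\perp$. Consequently every root orthogonal to $\theta$ is a difference of two elements of $\mathcal R$.

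**Proposition 6.1.** *We have $d\in\{1,2,3,5\}$. For $d=2,3,5$ respectively, the constant $c_{04}$, $c_{13}$ or $c_{05}$ in Proposition 5.5 is nonzero.*

*Proof.* Add to $F$ a term $\epsilon u_1^5$. If $c_{05}=0$, we may add $\epsilon u_0u_1^3$ instead. If also $c_{13}=0$, we may add $\epsilon u_1^4$, and if also $c_{04}=0$, we may add $\epsilon u_1^3$. For general $(x,\epsilon)$, a linear change of variables makes the result a deformation of type $E_8$, $E_7$, $E_6$ or $D_4$, respectively.

Let $\theta$ be the root belonging to the node at the origin. The periods of the elements of $\mathcal R$ form a multiset that is stable under negation. Their symmetric functions are algebraic and single-valued in $(x,\epsilon)$, and hence rational. So these periods are the roots of a polynomial of degree $2\mathsf h-4$ over $\mathbb C[x,\epsilon]$, which we take to be indivisible by $\epsilon$.

Near a general point of $H$, the functions $\pm\varpi_H(x,\epsilon)$ are among these roots. Setting $\epsilon=0$ gives a nonzero polynomial over $\mathbb C[x]$ with the $12d-4$ distinct roots $\pm L_H$. Therefore
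$$6d\le\mathsf h .$$

Type $E_8$ is always available, so $d\le5$. If $d=4$, then $c_{05}=0$ by degree, and type $E_7$ gives the contradiction $24\le18$. For $d=2,3,5$, vanishing of the stated constant would likewise allow a type with $\mathsf h<6d$. ∎

**Proposition 6.2.** *Let $A^*$ be the classical system with the same value of $d$, with a suitable $\zeta$ if $d=1$. There is a linear map $\iota:V\to V^*$ such that, after scaling $\Delta$,*
$$\Delta=\Delta^*\circ\iota,\qquad\{\pm\ell_H\}=\{\pm\ell^*\circ\iota\}. \tag{6.2}$$

*Proof.* Let $d=1$. The quadric $\Delta$ is normal and is a square on a hyperplane, so it has rank three. It thus defines a smooth conic, and the four $H$ are tangent lines. The double plane is $\mathbb P^1\times\mathbb P^1$. Choosing all the $H^+$ in one ruling, we get $\sum\ell_H=0$ from (3.3). Define $\iota$ by identifying the $\ell_H$ with $a_1-b_1$, $b_1-a_2$, $a_2-b_2$ and $b_2-a_1$.

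A smooth conic tangent to these four lines is determined by its point of contact with $a_1=b_1$. For $\Delta^*$, that point is given by $\zeta=(b_2-a_1)/(a_2-a_1)$. As $\zeta$ ranges over $\mathbb C\setminus\{0,1\}$, every possible point occurs.

Now let $d=2,3,5$. Replacing $F$ by $s^{-6}F(s^2u_0,su_1)$ preserves the periods and scales $\Delta$, so we may make the constant of Proposition 6.1 equal to $1$. Then $F$ is a deformation of type $E_6$, $E_7$ or $E_8$, and $\mathsf h=6d$. Equality holds in the count above, so the periods of $\mathcal R$ are exactly the forms $\pm L_H$. One of the finitely many bijections between these two sets is valid on a Zariski dense set of $x$. It defines a linear map
$$\xi:V\to\theta^\perp$$
lifting the period map. For general $x$ the values $\pm L_H(x)$ are distinct. Hence only $\pm\theta$ vanish at $\xi(x)$, and the origin is the only singular point of the surface.

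By Proposition 2.4, all of this applies to $A^*$, giving $F^*$ and $\xi^*:V^*\to\theta^\perp$. The forms (2.2) have no common zero other than the origin, so $\xi^*$ is injective. By dimensions it is bijective.

Put $\iota=(\xi^*)^{-1}\xi$. The second assertion of (6.2) is immediate. For general $x$, the polynomials $F_x$ and $F^*_{\iota x}$ differ by a substitution (6.1). This substitution fixes the origin, which is the unique singular point. It therefore preserves the coefficient of $u_0^2$, which proves the first assertion. ∎

Let $\iota$ be any linear map satisfying (6.2). The forms (2.2) take integer values on $\iota\Lambda$. For $d\le3$ this means that $\iota\Lambda\subset\Lambda^*$. For $d=5$, the coordinates of each $\iota v$ are all integers or all halves of odd integers. In that case we replace $\Lambda$ by its subgroup $\Lambda\cap\iota^{-1}\Lambda^*$, of index at most two.

**Lemma 6.3.** *For every $c\in V^*$, the system $A^c_v(x)=A^*_{\iota v}(\iota x+c)$ is admissible. With its invariant lines suitably labeled, it has the same functions $z_v$ as $A$.*

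*Proof.* None of the forms $\ell^*$ vanishes on $\iota V$. Neither does $M_2$, since $\Delta$ is not a square. By (2.1), $A^c$ is defined and of Poincaré type, and its action is $S^*\circ\iota$.

Proposition 4.2, applied to $A$ and $A^*$, gives $f^*\circ\iota=\epsilon f$ on $B$ for a constant $\epsilon$. By (4.3), the form attached to $H^+$ by $A^c$ is $\epsilon\ell_H$ for every $H$. So $\epsilon=\pm1$, and by relabeling we may take $\epsilon=1$. The functions $z_v$ of the two systems now have the same divisor, and both equal $1$ on $B$. Hence they coincide. In particular, Definition 3.2(a) holds.

Since $B$ is normal, $\dim\iota V\ge3$. So the image of a divisor $D\ne B$ lies neither in $\{\Delta^*=0\}$ nor in a finite union of lines. By (2.1) and (3.1), the coefficients of $\sigma^*$ are regular at a general point of $\iota D$, in one of the gauges of Proposition 2.4. Substituting $\iota x+\hbar c$ gives (b). ∎

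## 7. Classification of three-term relations

It remains to show that $A$ is equivalent to $A^c$ for some $c$. We construct a formal equivalence and then bound its poles. The main tool is the following lemma.

**Lemma 7.1.** *Let $x_0\in H=\{\ell=0\}$. Let $\mathcal O$ be the ring of holomorphic germs on $H$ at $x_0$, with fraction field $\mathcal K$. Suppose that*
$$T=\sum_i\psi_i(\hbar/\ell)\,T_i,\qquad T_i\in\mathcal K[[\ell,\hbar]],$$
*where the finitely many $\psi_i\in\mathbb C[[s]]$ are linearly independent over $\mathbb C(s)$. If every $\hbar$-coefficient of $T$ is meromorphic near $x_0$ in $V$, with poles only on $H$, then every $T_i$ lies in $\mathcal O[[\ell,\hbar]]$.*

*Proof.* We have $T\in\mathcal O((\ell))[[\hbar]]$. Apply to the coefficients any linear functional on $\mathcal K$ that kills $\mathcal O$, and take the part of a given total degree in $(\ell,\hbar)$. The result is a linear relation among the $\psi_i$ with polynomial coefficients, so it is trivial. ∎

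We will apply this at a smooth point $x_0$ of $B$ on $H$. Such points exist by normality. At such a point $\Delta$ is a coordinate, so
$$w\notin\operatorname{Frac}\mathbb C[[x-x_0]]. \tag{7.1}$$

We also need a remark on products $g(y)=\prod\Gamma(y-c)^{m_c}$ with $\sum m_c=0$. Stirling's series for $g$ has the form $y^\gamma\psi(1/y)$, with $\psi(0)=1$. Suppose that $\psi$, or the series for $g'/g$, is rational. Comparing zeros and poles in $g(y+1)/g(y)$, or residues in its logarithmic derivative, shows that the $m_c$ sum to zero on each class modulo $\mathbb Z$. So $g$ itself is rational. (When the hypothesis concerns $\psi$, we need this only for $\gamma\in\mathbb Z$.)

**Lemma 7.2.** *If $H$ in Lemma 3.4(ii) is not visible, then $g$ is rational. So, after enlarging $J$, we may assume that all exceptional hyperplanes in that lemma are visible.*

*Proof.* Take a smooth point $x_0$ of $B$ on $H$, and $v$ with $\ell(v)=1$. No other exceptional hyperplane contains $x_0$, and $\log z_v$ is holomorphic on $X$ there. By Lemmas 3.4 and 4.1, the coefficients of $J^3\Omega_v$ have poles near $x_0$ only on $H$. Along $H^+$, formulas (3.2) and (4.1) give
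$$J^3\Omega_v=T_0+\tfrac12\psi(\hbar/\ell)\,J^3\sigma,$$
where $T_0$ is regular and $\psi$ is the series for $g'/g$.

If $\psi$ were not rational, Lemma 7.1 would make $J^3\sigma$ a formal power series at $x_0$. Its term of order $\hbar^0$ is $w$ times a nonzero rational matrix, contrary to (7.1). So $g$ is rational, and it can be absorbed into $e$. ∎

Let $A'=A^c$, written in a gauge adapted to $B$, and use primes for its data. Since $z'_v=z_v$, we have
$$\eta:=d(\Psi'-\Psi)=\eta_0+\hbar\eta_1+\cdots,$$
where $\eta_j$ is an odd closed rational form on $X$, homogeneous of degree $-j$. If $\eta=d\log\rho$ with $\rho\bar\rho=1$, then
$$G=e'\operatorname{diag}(\rho,1)\,e^{-1} \tag{7.2}$$
is an even formal equivalence from $A$ to $A'$.

**Lemma 7.3.** *At a general point of $B$ there is such a $\rho$ for which $G\in PGL_2(\mathfrak o)$.*

*Proof.* This is the classical reduction at a simple turning point; compare [Wa]. Bring both $\Omega_v$ and $\Omega'_v$ to the form (4.4), so that they agree modulo $\hbar$. Suppose they agree modulo $\hbar^j$. The gauge transformation $\exp(\hbar^{j-1}\phi\,\Omega_v)$ changes $\Omega_v$ by $O(\hbar^j)$, and changes $-\det\Omega_v$ by
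$$\hbar^j(2\mathcal Q\,\partial_t\phi+\phi\,\partial_t\mathcal Q)+O(\hbar^{j+1}).$$
Since $\mathcal Q|_{\hbar=0}$ has a simple zero, we can choose $\phi$ so that the determinants agree modulo $\hbar^{j+1}$. The remaining difference is then a commutator with $\Omega_v$, and it is removed by a gauge transformation $1+O(\hbar^j)$.

In the limit we obtain $G$ over $\mathfrak o$ intertwining the two connections in the direction $v$. A solution of $\hbar\partial_v\sigma=[\Omega_v,\sigma]$ with $\sigma^2=1$ is determined by its leading term. So $G$ carries $\sigma$ to $\sigma'$, and it has the form (7.2) with $\partial_v\log\rho=\eta(v)$. The form $\eta-d\log\rho$ is closed and has no $dt$ component, so its coefficients are independent of $t$. They are odd in $w$, and hence zero. ∎

The contraction of $\eta_0$ with the Euler field is an odd constant, hence zero. So $\eta_0$ descends to the projectivization $\mathbb PX$. By Lemmas 3.4, 7.2 and 7.3, it has at most simple poles. Its residues are integers, except possibly for the residues $\pm\gamma_H$ along $H^\pm$, with $H$ visible.

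**Lemma 7.4.** *We can choose $c$ so that every $\gamma_H$ is an integer.*

*Proof.* Label the forms (2.2), with signs, so that $\ell_H=\ell_H^*\circ\iota$. Replacing $c$ by $c+c'$ adds $d(\partial_{c'}S^*\circ\iota)$ to $\eta_0$, and so adds $\ell^*_H(c')$ to $\gamma_H$. It therefore suffices to prove that
$$\sum n_H\gamma_H\in\mathbb Z\quad\text{whenever}\quad\sum n_H\ell_H^*=0,\ n_H\in\mathbb Z. \tag{7.3}$$

Let $X_0\subset\mathbb PX$ be the smooth surface above a general plane. The residue theorem gives
$$\sum\gamma_H(H^+-H^-)+C-\bar C=0\quad\text{in }H^2(X_0,\mathbb C),$$
for an integral divisor $C$. Thus $C+\sum\gamma_HH^+$ is invariant under the involution, and so is a multiple of the hyperplane class $H^++H^-$. Hence (7.3) holds for $(n_H)$ provided that some class $\beta\in H_2(X_0,\mathbb Z)$ satisfies
$$\beta\cdot H^\pm=\pm n_H\qquad\text{for all }H.$$
For $d=1$, the difference of the two rulings serves. Assume that $d>1$.

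The integer relations among the forms (2.2) are generated by four-term relations, with coefficients $\pm1$, of two kinds.

- The first kind involves the four forms vanishing on $a_i=a_{i'}=b_j=b_{j'}$, with four distinct indices if $d=5$.
- The second kind involves the four forms vanishing on a component of $\{M=0\}$. These are indexed by a perfect matching, together with $\sum a_i-\sum b_i$ if $d=2$.

Indeed, subtracting a multiple of a relation of the second kind leaves a relation among the forms $a_i-b_j$, or $a_i+a_j$, in independent variables. For $d=2,3$, this is a cycle in a complete bipartite graph, and hence a sum of four-cycles. For $d=5$, relations of the first kind express every $a_i+a_j$ integrally in terms of the independent forms $a_1+a_j$ and $a_2+a_3$.

Near a general point of any of these codimension three subspaces, $\mathbb PX^*$ is the product of a smooth variety and a three-dimensional ordinary double point. For the first kind, this holds because the transverse quadratic part of $\Delta^*$ is a Gauss discriminant with general $\zeta$. For the second kind, it holds because $M_0,M_1,M_2$ are part of a coordinate system. The components $H^\pm$ of the four hyperplanes are smooth divisors through the double point, from opposite rulings. So the generator of $H_2$ of the link $S^2\times S^3$ meets them with intersection numbers $\pm1$, and misses the other $H^\pm$. By (3.3), the signs are those of the relation.

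This gives the required class in the smooth locus of $\mathbb PX^*$. We now use the Lefschetz theorem for quasi-finite maps [GM, Part II, §1.2]: that smooth locus and the preimage of a general plane form a $2$-connected pair. So the class comes from a general plane section. The planes meeting $\{\Delta^*=0\}$ in a smooth curve form a connected family, and $\iota$ identifies $X_0$ with the surface above one of them. Transporting the class along this family gives $\beta$. ∎

**Proposition 7.5.** *If $\iota$ satisfies (6.2), then $A$ is equivalent to $A^c$ for some $c$.*

*Proof.* Choose $c$ as in Lemma 7.4. A smooth double plane is simply connected, so by the same Lefschetz theorem the smooth locus of $\mathbb PX$ is simply connected. Since $\eta_0$ has simple poles and integer residues, it is the logarithmic differential of a rational function. For $j\ge1$, Euler's formula shows that $\eta_j$ is exact. Hence $\eta=d\log\rho$ for a series $\rho$ with rational coefficients on $X$. The condition $\rho\bar\rho=1$ determines $\rho$ up to sign, and we choose the sign to agree with Lemma 7.3.

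Define $G$ by (7.2), and let $\operatorname{Ad}G$ be its matrix on traceless $2\times2$ matrices. This matrix is regular at $B$. By Lemmas 3.4 and 7.2, there is a polynomial $J_1(x,\hbar)$, not divisible by $\hbar$, such that $J_1\operatorname{Ad}G$ is regular at every divisor other than the visible hyperplanes.

Let $H$ be visible. The quotient of the gamma products (3.2) for $A'$ and $A$ has total exponent zero. Its Stirling series is $y^\gamma\psi(1/y)$, with $\gamma\in\mathbb Z$ by the choice of $c$. Along $H^+$ we have $\rho=(\text{unit})\,\ell^\gamma\psi(\hbar/\ell)$. After multiplying $J_1$ by a power of $\ell$, we therefore have
$$J_1\operatorname{Ad}G=\psi\,T_++T_0+\psi^{-1}T_-,$$
with $T_0$ and $T_\pm$ regular along $H^+$.

Suppose $\psi$ is not rational. By the remark before Lemma 7.2, neither is $\psi^2$. The series $\psi,1,\psi^{-1}$ satisfy first order rational recurrences in $y$, and no quotient of two of them is rational. They are therefore linearly independent over the rational functions. By Lemma 7.1, $T_+$ is a formal power series at a smooth point $x_0$ of $B$ on $H$. But $T_+|_{\hbar=0}$ has rank one, and its image determines an eigenline of $\sigma'|_{\hbar=0}$. That eigenline, and with it $w$, would be defined over $\operatorname{Frac}\mathbb C[[x-x_0]]$. This contradicts (7.1).

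So $\psi$ is rational for every $H$. Enlarging $J_1$ again, we find that all coefficients of $J_1\operatorname{Ad}G$ are polynomials in $x$. By homogeneity their degrees decrease, so only finitely many are nonzero. Thus $\operatorname{Ad}G$ is rational, and $G\in PGL_2(\mathbb C(x))$. ∎

**Theorem 7.6.** *Let $A$ be a nondegenerate rank two system in any number of variables.*

*(i) Its discriminant has degree $2$, $4$, $6$ or $10$.*

*(ii) Accordingly, let $A^*$ be the system of contiguous relations for ${}_2F_1(\zeta)$ with a suitable $\zeta\neq0,1$, for ${}_3F_2(1)$, for Saalschützian ${}_4F_3(1)$, or for very-well-poised ${}_9F_8(1)$. Then there are a linear map $\iota:V\to V^*$, a point $c\in V^*$ and $G\in PGL_2(\mathbb C(x))$ such that*
$$G(x+v)A_v(x)G(x)^{-1}=A^*_{\iota v}(\iota x+c).$$
*This holds for all $v\in\Lambda$ in the first three cases, and for all $v$ in a subgroup of index at most two in the last.*

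*(iii) The four systems $A^*$ are themselves nondegenerate.*

*Proof.* Combine Lemma 3.3 with Propositions 6.1, 6.2 and 7.5. Part (iii) is Proposition 2.4. ∎

The proof also produces the Coxeter symmetries, without using any hypergeometric transformation formula.

**Corollary 7.7.** *For $d=2,3,5$, identify $V^*$ with $\theta^\perp$ in $E_6$, $E_7$ or $E_8$. The stabilizer of $\theta$ is $S_6$, $W(D_6)$ or $W(E_7)$. Each of its elements is the linear part of an affine substitution carrying $A^*$ to an equivalent system, on a subgroup of index at most two when $d=5$.*

*Proof.* Such an element permutes $\mathcal R$, and hence the forms $\pm\ell^*$. It preserves the period point in $\mathfrak h/W$, and hence preserves $\Delta^*$, as in the proof of Proposition 6.2. Apply Proposition 7.5 with $A=A^*$ and with this element as $\iota$. ∎

**Remark 7.8.** For $d=3$, the $32$ forms $\pm(a_i-b_j)$ are, up to constants, the first coordinates that distinguish the $32$ cosets of $S_6$ in $W(D_6)$ in [FGS]. They are thus the periods of the $32$ roots $\alpha$ of $E_7$ with $(\alpha,\theta)=1$. Under this identification, the Hamming distance that classifies the three-term relations for $K$ is $|\alpha-\alpha'|^2$.

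## References

[Ao] K. Aomoto, *Les équations aux différences linéaires et les intégrales des fonctions multiformes*, J. Fac. Sci. Univ. Tokyo Sect. IA **22** (1975).

[AGV] V. I. Arnold, S. M. Gusein-Zade and A. N. Varchenko, *Singularities of Differentiable Maps*, Vol. II, Birkhäuser, 1988.

[BLS] W. A. Beyer, J. D. Louck and P. R. Stein, *Group theoretical basis of some identities for the generalized hypergeometric series*, J. Math. Phys. **28** (1987).

[BRS] F. J. van de Bult, E. M. Rains and J. V. Stokman, *Properties of generalized univariate hypergeometric functions*, Comm. Math. Phys. **275** (2007).

[FGS] M. Formichella, R. M. Green and E. Stade, *Coxeter group actions on ${}_4F_3(1)$ hypergeometric series*, Ramanujan J. **24** (2011).

[GM] M. Goresky and R. MacPherson, *Stratified Morse Theory*, Springer, 1988.

[Go] R. W. Gosper, *Strip mining in the abandoned orefields of nineteenth century mathematics*, in Computers in Mathematics, Dekker, 1990.

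[GMS] R. M. Green, I. D. Mishev and E. Stade, *Coxeter group actions and limits of hypergeometric series*, arXiv:1812.11676.

[KMNOY] K. Kajiwara, T. Masuda, M. Noumi, Y. Ohta and Y. Yamada, *${}_{10}E_9$ solution to the elliptic Painlevé equation*, J. Phys. A **36** (2003).

[Le] D. A. Leonard, *Orthogonal polynomials, duality and association schemes*, SIAM J. Math. Anal. **13** (1982).

[LS] F. Loeser and C. Sabbah, *Équations aux différences finies et déterminants d'intégrales de fonctions multiformes*, Comment. Math. Helv. **66** (1991).

[Lo] E. Looijenga, *A period mapping for certain semi-universal deformations*, Compositio Math. **30** (1975).

[Or] O. Ore, *Sur la forme des fonctions hypergéométriques de plusieurs variables*, J. Math. Pures Appl. **9** (1930).

[Ru] D. Rudenko, *Rational elliptic surfaces and the trigonometry of tetrahedra*, arXiv:1908.01141.

[Sab] C. Sabbah, *Lieu des pôles d'un système holonome d'équations aux différences finies*, Bull. Soc. Math. France **120** (1992).

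[Sak] H. Sakai, *Rational surfaces associated with affine root systems and geometry of the Painlevé equations*, Comm. Math. Phys. **220** (2001).

[Sat] M. Sato, *Theory of prehomogeneous vector spaces (algebraic part)*, Nagoya Math. J. **120** (1990).

[VW] A. Venkatesh and X. G. Wang, *The tetrahedral (or $6j$) symbol*, arXiv:2602.14908.

[Wa] W. Wasow, *Asymptotic Expansions for Ordinary Differential Equations*, Interscience, 1965.

[WLKSK] S. Weinbaum, E. Leibtag, R. Kalisch, M. Shalyt and I. Kaminer, *On conservative matrix fields: continuous asymptotics and arithmetic*, arXiv:2507.08138.
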